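\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\G}{\mathcal{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title[Uniform stability on nilpotent Lie groups]{Uniform $C^{0}$ stability of Ricci flow on nilpotent Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every left-invariant solution of Ricci flow on every nilpotent Lie group is stable in the $C^{0}$ norm for all time, with constants that depend only on the dimension. The perturbation need not be invariant, periodic, or decaying, and the group need not admit a soliton. Every perturbed solution is immortal and of Type III, and it is close to a nilsoliton at most points and scales. If the perturbation tends to zero at infinity, however slowly, then the rescaled solution converges to the same nilsoliton as the unperturbed one.
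\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Nilpotent Lie groups enter the study of Ricci flow through collapse. A manifold that collapses with bounded curvature is close to one with local nilpotent symmetry \cite{CFG}, so one hopes to describe collapsing immortal solutions by solutions that have such symmetry exactly. In dimension three, Lott carried out this program under curvature and diameter bounds \cite{Lott10}, and he has recently treated arbitrary immortal solutions on closed flat, Nil, and Sol manifolds \cite{Lott26}. For the program to be useful in higher dimensions, the symmetric models should be stable. Knopf \cite{Knopf} proves that several models with Abelian symmetry are stable among solutions that share the symmetry. Here we study arbitrary nilpotent groups, and perturbations that have no symmetry at all.

The question goes back to Guenther, Isenberg, and Knopf. Their Conjecture~2 in \cite{GIK06} concerns solutions that start close, in a suitable norm, to a homogeneous metric on a nilpotent group or one of its quotients. They establish linear stability of three low-dimensional solitons. Jablonski, Petersen, and Williams \cite{JPW} extend this to many more, including all two-step nilsolitons. Williams and Wu \cite{WW} deduce dynamical stability of such solitons in H\"{o}lder spaces of perturbations supported in a fixed ball, and they ask what decay at infinity would suffice. Left-invariant solutions themselves are well understood through work of Lauret \cite{Lauret11}; see \cite{Guzhvina} for closed almost flat manifolds and \cite{Gindi} for invariant flows on bundles. Stability with no decay hypothesis is known for Euclidean space, by Schn\"{u}rer, Schulze, and Simon \cite{SSS} and Koch and Lamm \cite{KL}, and for asymptotically conical expanders of positive curvature, by Deruelle and Lamm \cite{DL}. To our knowledge, it has not been established for any non-Abelian nilpotent group.

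Let $\G$ be a simply connected nilpotent Lie group of dimension $n$, and let $\fg$ be its algebra of left-invariant vector fields. The formula $\nabla^{0}_{X}Y=\frac12[X,Y]$, for $X,Y\in\fg$, defines a torsion-free connection that is preserved by the affine group $\G\rtimes\operatorname{Aut}(\G)$. We use it to perform the DeTurck trick:
\begin{equation}
\frac{\partial}{\partial t}g=-2\Rc(g)+\mathcal{L}_{W}g,\qquad W=\tr_{g}(\nabla^{g}-\nabla^{0}). \label{RDF}
\end{equation}
Solutions of (\ref{RDF}) become solutions of Ricci flow after pullback by the diffeomorphisms that $-W$ generates. The equation involves no background metric. Because $\G$ is unimodular, $W$ vanishes for every left-invariant metric, so every left-invariant Ricci flow $\bar g(t)$ solves (\ref{RDF}).

A left-invariant metric is a \emph{nilsoliton} if $\Rc+I$ is a derivation of $\fg$. (Flat $\R^{n}$ is included.) As $t\to\infty$, the metrics $\bar g(t)/2t$ converge in the pointed Cheeger--Gromov sense to a nilsoliton, possibly on a different group \cite{Lauret11}.

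\begin{example}
On the Heisenberg group, one has the self-similar solution
\[
\bar g(t)=(1+3t)^{1/3}(dx^{2}+dy^{2})+(1+3t)^{-1/3}(dz-x\,dy)^{2}.
\]
\end{example}

\begin{example}
Starting in dimension seven, there are nilpotent Lie algebras all of whose derivations are nilpotent. The corresponding groups carry no nilsoliton \cite{Lauret01}, and no rescaling turns $\bar g(t)$ into a fixed point.
\end{example}

\begin{example}
The mapping torus of a unipotent $\Lambda\neq I$ in $\operatorname{Gl}(N,\R)$ is a noncompact quotient of a nilpotent group $\R\ltimes\R^{N}$. It has no harmonic-Einstein metric, so it is not covered by \cite[Theorem~3]{Knopf}. The results below apply to it.
\end{example}

Given a left-invariant solution $\bar g(t)$ with distance function $d_{t}$, define
\[
d\nu_{x,t}(z)=t^{-n/2}e^{-d_{t}(x,z)/\sqrt{t}}\,d\mu_{\bar g(t)}(z).
\]
We shall see that the mass of $\nu_{x,t}$ lies between two positive constants that depend only on $n$. Our main result is the following.

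\begin{theorem}\label{Stable}
For each $n$, there exist positive constants $\varepsilon$, $C$, and $C_{0},C_{1},\ldots$ with the following property. Let $\bar g(t)$ be any left-invariant Ricci flow on any simply connected nilpotent Lie group $\G$ of dimension $n$. Let $g_{0}$ be a continuous metric with
\[
\delta:=\sup_{\G}|g_{0}-\bar g(0)|_{\bar g(0)}\leq\varepsilon.
\]
Then (\ref{RDF}) has a solution $g(t)$, smooth for $0<t<\infty$, that tends locally uniformly to $g_{0}$ as $t\searrow0$ and satisfies
\begin{align}
t^{k/2}\,|\bar\nabla^{k}(g(t)-\bar g(t))|_{\bar g(t)}&\leq C_{k}\delta\qquad(k\geq0),\label{Uniform}\\
|g(t)-\bar g(t)|_{\bar g(t)}^{2}(x)&\leq C\int_{\G}|g_{0}-\bar g(0)|^{2}_{\bar g(0)}\,d\nu_{x,t}.\label{Pointwise}
\end{align}
In particular, $|\Rm(g(t))|\leq C/t$. The solution is invariant under every affine transformation that preserves $\bar g(0)$ and $g_{0}$.
\end{theorem}

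We call a function or tensor \emph{regular} if it is smooth, and its left-invariant derivatives of every order are bounded on compact time intervals. If $g_{0}$ is regular, so is $g(t)$. It then agrees up to diffeomorphisms with the unique complete Ricci flow of bounded curvature that starts at $g_{0}$ \cite{Shi,CZ}.

The next result answers the question of Williams and Wu for nilpotent groups: no rate of decay is needed.

\begin{theorem}\label{Converge}
In the setting of Theorem~\ref{Stable}, make one of the following assumptions.
\begin{enumerate}
\item $|g_{0}-\bar g(0)|$ tends to zero at infinity, or lies in $L^{p}$ for some $p\in[2,\infty)$.
\item $g_{0}$ is invariant under a lattice in $\G$.
\end{enumerate}
Then for any choice of base points $x_{t}$, the manifolds $(\G,g(t)/2t,x_{t})$ converge smoothly as $t\to\infty$ to the nilsoliton that is the limit of $\bar g(t)/2t$. In case (1), $\sup|g(t)-\bar g(t)|_{\bar g(t)}\to0$. In case (2), $g(t)$ differs from a left-invariant metric by $\mathcal{O}(t^{-k})$ for every $k$.
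\end{theorem}

Nilsolitons also appear when neither assumption holds. Let $\mathcal{B}_{\vartheta}(t)$ be the set of $z\in\G$ for which the ball of radius $1/\vartheta$ about $z$ in $(\G,g(t)/2t)$ is not $\vartheta$-close in $C^{[1/\vartheta]}$ to a ball in a nilsoliton.

\begin{theorem}\label{Typical}
In the setting of Theorem~\ref{Stable}, for all $\vartheta>0$, $x\in\G$, and $T>0$,
\[
\int_{0}^{T}\nu_{x,T}(\mathcal{B}_{\vartheta}(t))\,\frac{dt}{t}\leq C(n,\vartheta).
\]
\end{theorem}

The method of \cite{GIK06,Knopf,WW} requires a fixed point with a spectral gap, modulo a finite-dimensional center manifold. That is not available here. There may be no fixed point, and slowly varying perturbations decay arbitrarily slowly. Moreover, the linearization contains a first-order term with no sign, so the maximum principle used in the flat case fails. Finally, an error of size $\delta^{2}$ per unit of $\log t$ would eventually destroy any estimate.

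Three facts take the place of a gap. First, the rescaled metrics $\bar g(t)/2t$ contract every direction in $\fg$, so every oscillation is driven toward high frequency. Using nilpotence, we turn this into damping for terms in divergence form. Second, the first-order terms can be integrated in time, up to divergences and quadratic errors. This step is borrowed from the correctors of homogenization theory and from Shatah's normal forms \cite{Shatah}. Third, convexity of the norm of the Lie bracket gives the zeroth-order terms a sign. The quadratic errors are then absorbed by a square-function estimate, which plays the role of the Carleson-type norm in \cite{KL}.

The first fact is special to nilpotent groups. We prove nothing about solvable groups of exponential growth, or about bundles over negatively curved bases.

In Section~\ref{Invariant}, we collect estimates for left-invariant solutions. In Section~\ref{Equation}, we derive the equation for a perturbation and choose weighted norms. Sections~\ref{Linear} and~\ref{Nonlinear} contain the linear and nonlinear estimates, respectively. The theorems are proved in Section~\ref{Proofs}. Unless we say otherwise, constants depend only on $n$ and on the number of derivatives involved. Repeated indices are summed.

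\section{Left-invariant solutions}\label{Invariant}

\subsection{The rescaled bracket flow}

The formalism of this section is due to Lauret \cite{Lauret01,Lauret11}. Let $\mu=(c_{ijk})$ be a Lie bracket on $\R^{n}$, with norm $|\mu|^{2}=\sum c_{ijk}^{2}$. For $E\in\operatorname{gl}(n,\R)$, set
\[
\pi(E)\mu=E\mu(\cdot,\cdot)-\mu(E\cdot,\cdot)-\mu(\cdot,E\cdot).
\]
Then $\pi$ is a representation with $\pi(E)^{T}=\pi(E^{T})$, and $E$ is a derivation exactly when $\pi(E)\mu=0$. If $\mu$ is nilpotent, then the Ricci endomorphism of the associated left-invariant metric is determined by
\begin{equation}
\langle\Rc_{\mu},E\rangle=\tfrac14\langle\pi(E)\mu,\mu\rangle\qquad(E\in\operatorname{gl}(n,\R)).\label{Moment}
\end{equation}
We write $D=D_{\mu}=\Rc_{\mu}+I$.

Put $t=e^{2\tau}$ and $\gamma(\tau)=\bar g(t)/2t$. A dot denotes $\partial/\partial\tau$. Then $\dot\gamma=-2\gamma(D\cdot,\cdot)$. Choose a $\gamma(\tau)$-orthonormal basis $e_{i}(\tau)$ of $\fg$ evolving by $\dot e_{i}=De_{i}$, and let $\mu(\tau)$ denote its structure constants. By (\ref{Moment}),
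\begin{equation}
\dot\mu=-\pi(D_{\mu})\mu=-\operatorname{grad}\big(|\Rc_{\mu}|^{2}-\tfrac12|\mu|^{2}\big).\label{Bracket}
\end{equation}
Let $\mathcal{K}$ be the compact set of nilpotent brackets with $|\mu|^{2}\leq4n$.

\begin{lemma}\label{Energy}
The solution $\mu(\tau)$ exists and lies in $\mathcal{K}$ for all $\tau\in\R$, and $\int_{\R}|\dot\mu|^{2}\,d\tau\leq C$.
\end{lemma}

\begin{proof}
Because $\tr\Rc_{\mu}=-|\mu|^{2}/4$, one has
\[
\frac{d}{d\tau}|\mu|^{2}=2|\mu|^{2}-8|\Rc_{\mu}|^{2}\leq2|\mu|^{2}-\frac{|\mu|^{4}}{2n}.
\]
Also, $\mu\to0$ as $\tau\to-\infty$. This proves the first claim. The second follows because (\ref{Bracket}) is the gradient flow of a function that is bounded on $\mathcal{K}$.
\end{proof}

That function is a polynomial, so {\L}ojasiewicz's theorem shows that $\mu(\tau)$ converges to a nilsoliton bracket $\mu_{\infty}$ as $\tau\to\infty$. In exponential coordinates, the metric depends smoothly on the bracket. This gives the convergence of $\bar g(t)/2t$ mentioned above.

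\subsection{Uniform contraction}

\begin{lemma}\label{Positive}
There exist $\alpha,\Lambda>0$ such that for every $\mu\in\mathcal{K}$,
\[
D_{+}:=D_{\mu}+\lambda I\geq\alpha I,\qquad\text{where }\lambda=\Lambda|\pi(D_{\mu})\mu|^{2}.
\]
\end{lemma}

\begin{proof}
By compactness, it suffices to show that $D>0$ whenever $D$ is a derivation. This is due to Heber \cite{Heber}, and we recall a proof. Suppose that $DX=\xi X$ with $X\neq0$ and $\xi\leq0$. Then $E=\ad X$ is a derivation with $[D,E]=\xi E$. By (\ref{Moment}),
\[
|\pi(E^{T})\mu|^{2}=\langle\pi([E,E^{T}])\mu,\mu\rangle=4\tr(D[E,E^{T}])=4\xi|E|^{2}\leq0.
\]
So $E^{T}$ is a derivation, and it preserves the lower central series. Hence $EE^{T}$ is nilpotent, which forces $E=0$. But $\Rc(X,X)\geq0$ for central $X$, so $\xi\geq1$. This is a contradiction.
\end{proof}

Along the flow, $\lambda=\Lambda|\dot\mu|^{2}$ is integrable. For every fixed $X\in\fg$, we obtain
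\begin{equation}
\frac{d}{d\tau}|X|^{2}_{\gamma}\leq-2(\alpha-\lambda)|X|_{\gamma}^{2},\qquad
|X|_{\gamma(\tau_{1})}\leq Ce^{-\alpha(\tau_{1}-\tau)}|X|_{\gamma(\tau)}\quad(\tau\leq\tau_{1}).\label{Contract}
\end{equation}

\section{The equation for a perturbation}\label{Equation}

\subsection{Structure of the equation}

Let $\mathbb{V}$ be the space of symmetric $n\times n$ matrices. Given a solution $g(t)$ of (\ref{RDF}), define $y:\G\to\mathbb{V}$ by
\[
G=\big(g(e_{i},e_{j})/2t\big)=e^{y}.
\]
When either is small, $|y|$ is comparable to $|g-\bar g|_{\bar g}$. We write $ey=(e_{1}y,\ldots,e_{n}y)$, $e_{I}=e_{i_{1}}\cdots e_{i_{k}}$ for $|I|=k$, and $\Delta=e_{i}e_{i}$. Define operators on $\mathbb{V}$, depending on $\tau$ but constant in space, by
\[
Py=\pi(y)\mu\qquad\text{and}\qquad A=\tfrac12P^{\ast}P\geq0.
\]

\begin{lemma}\label{Structure}
Equation (\ref{RDF}) is equivalent to
\begin{equation}
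\dot y=a^{ij}(y)e_{i}e_{j}y+b^{i}(y,\mu)e_{i}y+q(y)(ey,ey)+f(y,\mu),\label{Main}
\end{equation}
where $(a^{ij})=e^{-y}$, the maps $b^{i}$, $q$, $f$ are smooth and depend only on $n$, and $q(y)$ is bilinear. For $|y|\leq1$ and $\mu\in\mathcal{K}$, one has
\begin{gather}
f+Ay=f_{1}(y,\mu)Py,\quad\text{with }f_{1}\text{ smooth and }f_{1}(0,\mu)=0,\label{f1}\\
|\langle y,f+Ay\rangle|\leq C|y||Py|^{2}.\label{f2}
\end{gather}
\end{lemma}

\begin{proof}
By DeTurck's computation, the right side of (\ref{RDF}) equals $g^{ij}\nabla^{0}_{i}\nabla^{0}_{j}g$, plus terms quadratic in $\nabla^{0}g$, plus terms linear in the curvature of $\nabla^{0}$. In our frame, $\nabla^{0}G=eG+\mu\ast G$. Expanding and substituting $G=e^{y}$ gives the form (\ref{Main}).

To find $f$, we may take $y$ constant, so that $W=0$. The frame $G^{-1/2}e_{i}$ is orthonormal for $g/2t$, with structure constants $\mu_{y}=e^{\pi(y)/2}\mu$. Hence
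\[
\dot G=-2G^{1/2}\Rc_{\mu_{y}}G^{1/2}+\Rc_{\mu}G+G\Rc_{\mu}.
\]
Multiplying on both sides by $G^{-1/2}$ yields
\begin{equation}
\frac{\sinh(\ad_{y}/2)}{\ad_{y}/2}\,f=-2(\Rc_{\mu_{y}}-\Rc_{\mu})+2\big(\cosh(\ad_{y}/2)-1\big)\Rc_{\mu},\label{Formula}
\end{equation}
where $\ad_{y}=[y,\cdot\,]$ acts on matrices. Now
\[
\mu_{y}-\mu=\frac{e^{\pi(y)/2}-1}{\pi(y)}\,Py.
\]
So by (\ref{Moment}), the first term on the right side of (\ref{Formula}) is a smooth linear operator applied to $Py$, and this operator is $-\frac12P^{\ast}$ at $y=0$. The second term is an operator that vanishes at $y=0$, applied to $[y,\Rc_{\mu}]$. This commutator is linear in $Py$, because
\[
4\langle[y,\Rc_{\mu}],E\rangle=\langle\pi([y,E])\mu,\mu\rangle=\langle\pi(E)\mu-\pi(E^{T})\mu,Py\rangle.
\]
This proves (\ref{f1}).

Because $\ad_{y}$ is symmetric and annihilates $y$, pairing (\ref{Formula}) with $y$ gives
\[
\langle y,f\rangle=-\tfrac12\big\langle\pi(y)(e^{\pi(y)}-1)\mu,\mu\big\rangle=-\frac12\Big\langle\frac{e^{\pi(y)}-1}{\pi(y)}Py,Py\Big\rangle.
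\]
Since $\langle y,Ay\rangle=\frac12|Py|^{2}$, estimate (\ref{f2}) follows.
\end{proof}

Set $B^{i}=b^{i}(0,\mu)$. We write (\ref{Main}) as
\begin{gather}
\dot y=\bL y+\N,\qquad\bL=\Delta+B^{i}e_{i}-A,\label{Split}\\
\N=(a^{ij}-\delta^{ij})e_{i}e_{j}y+(b^{i}-B^{i})e_{i}y+q(ey,ey)+f_{1}Py.\label{DefineN}
\end{gather}
We shall need no property of the $B^{i}$ beyond their smooth dependence on $\mu$.

The principal part of (\ref{Main}) is scalar and uniformly parabolic. The metrics $\gamma(\tau)$ have uniformly bounded geometry, since $\mu\in\mathcal{K}$ and $\G$ is simply connected. So standard theory applies (compare \cite{Shi}). Regular data have a unique regular solution, which continues as long as $|y|_{C^{3}}$ stays bounded. Here $|y|_{C^{k}}=\sup_{\G}\sum_{|I|\leq k}|e_{I}y|$. Linear systems with principal part $\Delta$ and regular data have unique regular solutions.

\subsection{Weighted norms}

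Fix $x\in\G$ and a final time $T=e^{2\tau_{1}}$. Let $dz$ be the volume measure of $\gamma(\tau_{1})$, which is a Haar measure. For $\tau\leq\tau_{1}$, define
\[
\ell(\tau)=|\dot\mu(\tau)|+e^{-\alpha(\tau_{1}-\tau)}.
\]
Then $\ell\leq C$, $\lambda\leq C\ell^{2}$, and $\int_{-\infty}^{\tau_{1}}\ell^{2}\,d\tau\leq C$.

\begin{lemma}\label{Weight}
There is a smooth function $\varrho>0$ on $\G$ such that $C^{-1}\nu_{x,T}\leq\varrho\,dz\leq C\nu_{x,T}$, $C^{-1}\leq\int\varrho\,dz\leq C$, and
\begin{equation}
|e_{I}(\tau)\varrho|\leq C\ell(\tau)\varrho\qquad(|I|\geq1,\ \tau\leq\tau_{1}).\label{Slow}
\end{equation}
\end{lemma}

\begin{proof}
Lengths in this proof are measured by $\gamma(\tau_{1})$. Let $\phi(\exp Z)=\phi_{0}(|Z|)$ be a smooth nonnegative bump function supported where $|Z|\leq1$, and set
\[
\varrho(z)=\int_{\G}e^{-\sqrt2\operatorname{dist}(x,w)}\phi(w^{-1}z)\,dw.
\]
Then $\varrho$ is comparable to $e^{-\sqrt2\operatorname{dist}(x,\cdot)}$, and $|e_{I}(\tau_{1})\varrho|\leq C\varrho$. Together with (\ref{Contract}), this gives (\ref{Slow}).

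By the Campbell--Hausdorff formula, a path of length $r$ from the identity ends at a point $\exp Z$ with $|Z|\leq C(1+r)^{n}$. Haar measure is Lebesgue measure in these coordinates, so the mass bounds follow.
\end{proof}

We write $(u,w)=\int\langle u,w\rangle\varrho\,dz$, $\|u\|^{2}=(u,u)$, and $\|u\|_{k}^{2}=\sum_{|I|\leq k}\|e_{I}u\|^{2}$. Left-invariant fields are divergence free. So for regular $u$ and $w$,
\begin{equation}
|(e_{i}u,w)+(u,e_{i}w)|\leq C\ell\|u\|\|w\|\qquad\text{and}\qquad|(e_{I}u,w)|\leq C\|u\|\|w\|_{|I|}.\label{Parts}
\end{equation}
Throughout Sections~\ref{Linear} and~\ref{Nonlinear}, suprema and integrals in time are over an interval $[\tau_{0},\tau_{1}]$. No constant depends on this interval or on $x$.

\section{Linear estimates}\label{Linear}

\subsection{Forcing terms in divergence form}

For a function $U:\G\to\fg^{\otimes k}\otimes\mathbb{V}$, define $\dv U:\G\to\mathbb{V}$ by linear extension of
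\[
\dv(X_{1}\otimes\cdots\otimes X_{k}\otimes\varphi)=X_{1}\cdots X_{k}\varphi.
\]
This operator is independent of time. We measure $U$ using $\gamma(\tau)$. Then (\ref{Parts}) gives $|(\dv U,w)|\leq C\|U\|\|w\|_{k}$.

\begin{lemma}\label{Cascade}
There is an integer $M=M(n)\geq2$ with the following property. Let $F^{i}$, $H^{i}$, and $u$ be regular, with
\[
\dot u=\bL u+e_{i}F^{i}\qquad\text{and}\qquad u(\tau_{0})=e_{i}H^{i}.
\]
Then $u=\sum_{k=1}^{M}\dv U_{k}$ for regular functions $U_{k}:\G\to\fg^{\otimes k}\otimes\mathbb{V}$ that satisfy
\[
\sup\|U_{k}\|^{2}+\int\|U_{k}\|^{2}\,d\tau\leq C\Big(\|H\|^{2}+\int\|F\|^{2}\,d\tau\Big).
\]
\end{lemma}

\begin{proof}
Let $R_{i}$ denote $\ad e_{i}$, acting on $\fg^{\otimes k}$ as a derivation. Let $\nabla_{i}=e_{i}+R_{i}$, where $e_{i}$ differentiates the coefficients of $U$ in a fixed basis. Then there are two ways to move a derivative inside:
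\[
e_{i}\dv U=\dv(e_{i}\otimes U)=\dv(\nabla_{i}U).
\]
The operators $A$ and $B^{i}$ act only on $\mathbb{V}$ and commute with $\dv$. Define $U_{1},\ldots,U_{M}$ successively by
\begin{align*}
\dot U_{k}&=\nabla_{i}\nabla_{i}U_{k}-AU_{k}+J_{k}\qquad(k<M),\\
\dot U_{M}&=\nabla_{i}\nabla_{i}U_{M}-AU_{M}+B^{i}\nabla_{i}U_{M}+J_{M},
\end{align*}
where $J_{1}=e_{i}\otimes F^{i}$ and $J_{k}=e_{i}\otimes B^{i}U_{k-1}$ for $k\geq2$. Take $U_{1}(\tau_{0})=e_{i}\otimes H^{i}$, and $U_{k}(\tau_{0})=0$ for $k\geq2$. Then $\sum\dv U_{k}$ solves the same initial value problem as $u$, so the two are equal.

We estimate $U_{k}$ in a norm that makes the $R_{i}$ small. Let $\fg^{1}=\fg$ and $\fg^{j+1}=[\fg,\fg^{j}]$. For $\kappa\in(0,1]$, define an inner product on $\fg$ by
\[
|X|_{\ast}^{2}=\sum_{j=1}^{n}\kappa^{2j}\,|X\bmod\fg^{j+1}|^{2},
\]
using the quotient norms of $\gamma(\tau)$. Since $\fg^{n+1}=0$, it is equivalent to $\gamma(\tau)$, with constants depending on $n$ and $\kappa$. It has two further properties.

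First, $[e_{i},X]\bmod\fg^{j+1}$ depends only on $X\bmod\fg^{j}$, and vanishes for $j=1$. Therefore $|[e_{i},X]|_{\ast}\leq\kappa|\mu||X|_{\ast}$. So $R_{i}$ has norm at most $\theta:=2\sqrt n\,M\kappa$ on $\fg^{\otimes k}$ for $k\leq M$. We will have $\theta\leq1$.

Second, a quotient norm is the norm of a shortest representative, so it obeys the differential inequality in (\ref{Contract}). Thus a fixed tensor $U$ of degree $k$ satisfies $\frac{d}{d\tau}|U|_{\ast}^{2}\leq-2k(\alpha-\lambda)|U|_{\ast}^{2}$.

Expand $\nabla_{i}\nabla_{i}=\Delta+2R_{i}e_{i}+R_{i}R_{i}$, and use (\ref{Parts}) and $A\geq0$. With $\chi_{k}=0$ for $k<M$ and $\chi_{M}=1$, we get
\begin{align*}
\frac{d}{d\tau}\|U_{k}\|_{\ast}^{2}
&\leq-2k(\alpha-\lambda)\|U_{k}\|_{\ast}^{2}-2\|eU_{k}\|_{\ast}^{2}+C(\ell+\theta+\chi_{k})\|U_{k}\|_{\ast}\|eU_{k}\|_{\ast}\\
&\qquad+C(\theta^{2}+\chi_{k})\|U_{k}\|_{\ast}^{2}+2\|U_{k}\|_{\ast}\|J_{k}\|_{\ast}\\
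&\leq\big\{-2k\alpha+2k\lambda+C'(\ell^{2}+\theta^{2}+\chi_{k})\big\}\|U_{k}\|_{\ast}^{2}+2\|U_{k}\|_{\ast}\|J_{k}\|_{\ast}.
\end{align*}
The constant $C'$ is independent of $M$ and $\kappa$. Choose $M\geq2$ with $2(M-1)\alpha\geq C'$. Then choose $\kappa$ so that $\theta\leq1$ and $C'\theta^{2}\leq\alpha/2$. For each $k$, it follows that
\[
\frac{d}{d\tau}\|U_{k}\|_{\ast}^{2}\leq(-\alpha+C\ell^{2})\|U_{k}\|_{\ast}^{2}+C\|J_{k}\|_{\ast}^{2}.
\]
Because $\int\ell^{2}\,d\tau\leq C$, Gronwall's inequality and induction on $k$ finish the proof.
\end{proof}

\subsection{Removing the first-order term}

We next compare $\bL$ with the dissipative operator $\Delta-A$. Define $\zeta^{i}(\tau)\in\operatorname{End}(\mathbb{V})$ by
\begin{equation}
D_{+}^{ij}\zeta^{j}+A\zeta^{i}=B^{i}.\label{Corrector}
\end{equation}
The left side is a symmetric operator bounded below by $\alpha$. So $\zeta$ is a smooth function of $\mu$ near $\mathcal{K}$, whence $|\zeta|\leq C$ and $|\dot\zeta|\leq C|\dot\mu|$.

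\begin{lemma}\label{Decompose}
Let $y$ be a regular solution of (\ref{Split}), and let $v$ solve
\[
\dot v=\Delta v-Av+\N,\qquad v(\tau_{0})=y(\tau_{0}).
\]
Then there exist regular $U_{k}$ such that
\begin{equation}
y=v+\zeta^{i}e_{i}v+\sum_{k=1}^{M}\dv U_{k}.\label{Expansion}
\end{equation}
Moreover, with $\|U\|^{2}=\sum_{k}\|U_{k}\|^{2}$ and $\mathcal{V}^{2}=\|ev\|^{2}+\|Pv\|^{2}+\|U\|^{2}$,
\begin{multline}
\sup\big(\|v\|^{2}+\|U\|^{2}\big)+\int\mathcal{V}^{2}\,d\tau\\
\leq C\Big(\|y(\tau_{0})\|^{2}+\int\|\N\|^{2}\,d\tau+\sup_{\sigma}\Big|\int_{\tau_{0}}^{\sigma}(v,\N)\,d\tau\Big|\Big).\label{LinearEstimate}
\end{multline}
\end{lemma}

\begin{proof}
By (\ref{Parts}),
\[
\frac{d}{d\tau}\|v\|^{2}\leq-\|ev\|^{2}-\|Pv\|^{2}+C\ell^{2}\|v\|^{2}+2(v,\N).
\]
Integrating and applying Gronwall's inequality bounds the terms in (\ref{LinearEstimate}) that involve $v$.

Let $u=y-v-\zeta^{i}e_{i}v$. Using $\dot e_{j}=D^{ij}e_{i}$, one computes that
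\[
\dot u-\bL u=(B^{i}-D^{ij}\zeta^{j}-A\zeta^{i}-\dot\zeta^{i})e_{i}v+\zeta^{i}[\Delta,e_{i}]v+\zeta^{i}e_{i}(Av-\N)+B^{j}\zeta^{i}e_{j}e_{i}v.
\]
By (\ref{Corrector}), the first coefficient is $\lambda\zeta^{i}-\dot\zeta^{i}$. Also, $[\Delta,e_{i}]=(c_{jik}+c_{kij})e_{j}e_{k}$. Hence $\dot u-\bL u=e_{j}F^{j}$, where
\[
F^{j}=(\lambda\zeta^{j}-\dot\zeta^{j})v+(c_{jik}+c_{kij})\zeta^{i}e_{k}v+\zeta^{j}(Av-\N)+B^{j}\zeta^{i}e_{i}v.
\]
In particular,
\[
|F|\leq C\big(\ell|v|+|ev|+|Pv|+|\N|\big).
\]
Furthermore, $u(\tau_{0})=e_{i}H^{i}$ with $H^{i}=-\zeta^{i}y(\tau_{0})$. The result now follows from Lemma~\ref{Cascade} and the estimate for $v$.
\end{proof}

\section{The nonlinear estimate}\label{Nonlinear}

Fix an integer $m>n/2+2$ so large that $K=2m-2\geq M+1$. In this section, $y$ is a regular solution of (\ref{Main}) with
\begin{equation}
|y|_{C^{m}}\leq\eta\quad\text{on }[\tau_{0},\tau_{1}],\label{Bootstrap}
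\end{equation}
where $\eta>0$ is small. The constants below do not depend on $\eta$. Define
\[
E_{k}=\sum_{|I|=k}\|e_{I}y\|^{2}\qquad\text{and}\qquad\mathcal{Y}^{2}=\|Py\|^{2}+\sum_{k=1}^{K+1}E_{k}.
\]
Notice that $\mathcal{Y}$ does not control $\|y\|$. By Lemma~\ref{Structure}, it does control the time derivative: $\|\dot y\|\leq C\mathcal{Y}$.

\subsection{The nonlinear terms}

The pointwise size of $\langle y,\N\rangle$ is only linear in the derivatives of $y$. The key observation is that after integration, it behaves as if it were quadratic.

\begin{lemma}\label{Null}
One has $\|\N\|_{M}\leq C\eta\mathcal{Y}$. For every $\sigma\in[\tau_{0},\tau_{1}]$,
\[
\Big|\int_{\tau_{0}}^{\sigma}(y,\N)\,d\tau\Big|\leq C\eta\Big(\sup\|y\|_{1}^{2}+\int\mathcal{Y}^{2}\,d\tau\Big).
\]
\end{lemma}

\begin{proof}
Let $|I|\leq M$. By (\ref{DefineN}), each term of $e_{I}\N$ has a bounded coefficient and at least two factors chosen from $y$, its derivatives, and $Py$. At least one factor is a derivative or $Py$. The total order is at most $M+2<2m$, so at most one factor has order greater than $m$. With (\ref{Bootstrap}), this proves the first claim.

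For the second, consider the four terms of (\ref{DefineN}). We integrate by parts once in the first, estimate the third directly, and apply (\ref{f2}) to the fourth. Their total contribution to $(y,\N)$ is at most $C\eta(\mathcal{Y}^{2}+\ell^{2}\|y\|^{2})$ in absolute value.

The remaining contribution is $\int\omega^{i}[e_{i}y]\varrho\,dz$, where
\[
\omega^{i}(y,\mu)[\,\cdot\,]=\big\langle y,(b^{i}(y,\mu)-B^{i})\,\cdot\,\big\rangle
\]
is a linear form on $\mathbb{V}$ that vanishes to second order at $y=0$. Define
\[
\psi^{i}=(D_{+}^{-1})^{ij}\omega^{j}\qquad\text{and}\qquad\mathcal{J}=\int\psi^{i}[e_{i}y]\varrho\,dz.
\]
Then $|\psi|+|\partial_{\mu}\psi|\leq C|y|^{2}$ and $|\partial_{y}\psi|\leq C|y|$. In particular, $|\mathcal{J}|\leq C\eta\|y\|_{1}^{2}$. Because $\dot e_{j}=D^{ij}e_{i}$ and $D=D_{+}-\lambda I$, we have
\[
\dot{\mathcal{J}}=\int\Big\{\omega^{i}[e_{i}y]+(\partial_{\mu}\psi^{i}\cdot\dot\mu-\lambda\psi^{i})[e_{i}y]+(\partial_{y}\psi^{i}\cdot\dot y)[e_{i}y]+\psi^{i}[e_{i}\dot y]\Big\}\varrho\,dz.
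\]
Integrating the last term by parts and recalling that $\|\dot y\|\leq C\mathcal{Y}$, we find that
\[
\Big|\dot{\mathcal{J}}-\int\omega^{i}[e_{i}y]\varrho\,dz\Big|\leq C\eta\big(\mathcal{Y}^{2}+\ell\|y\|\mathcal{Y}\big)\leq C\eta\big(\mathcal{Y}^{2}+\ell^{2}\|y\|^{2}\big).
\]
The claim follows by integration in time.
\end{proof}

\subsection{Closing the estimate}

\begin{proposition}\label{Apriori}
There exist $\eta=\eta(n)>0$ and $C=C(n)$ such that (\ref{Bootstrap}) implies
\[
\sup\|y\|_{K}^{2}+\int\mathcal{Y}^{2}\,d\tau\leq C\|y(\tau_{0})\|_{K}^{2}.
\]
\end{proposition}

\begin{proof}
Take $v$, $U$, and $\mathcal{V}$ from Lemma~\ref{Decompose}. Because everything is regular, the quantity
\[
\mathcal{X}=\sup\big(\|y\|_{K}^{2}+\|v\|^{2}+\|U\|^{2}\big)+\int(\mathcal{Y}^{2}+\mathcal{V}^{2})\,d\tau
\]
is finite. We bound it in four steps.

\textsc{Step 1.} We control the higher derivatives of $y$ by the first. Let $1\leq|I|=k\leq K$. Differentiating (\ref{Main}) gives
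\[
\Big|\frac{\partial}{\partial\tau}(e_{I}y)-a^{ij}e_{i}e_{j}e_{I}y\Big|\leq C\sum_{1\leq|J|\leq k+1}|e_{J}y|.
\]
Indeed, the time derivative of the frame contributes terms of order $k$, and commutators contribute terms of order at most $k+1$. Every term contains a derivative of $y$. In each product, the total order is at most $K+2=2m$, so (\ref{Bootstrap}) bounds all factors but one. For small $\eta$, we have $(a^{ij})\geq\frac34I$, and integration by parts yields
\[
\dot E_{k}\leq-E_{k+1}+C(E_{1}+\cdots+E_{k}).
\]
Multiply by $\beta^{k}$, with $\beta=\beta(n)>0$ small, and sum over $k$. The terms $E_{2},\ldots,E_{K}$ on the right are absorbed. Integrating in time, we obtain
\begin{equation}
\sup\sum_{k=1}^{K}E_{k}+\int\mathcal{Y}^{2}\,d\tau\leq C\|y(\tau_{0})\|_{K}^{2}+C\int\big(\|ey\|^{2}+\|Py\|^{2}\big)\,d\tau.\label{Higher}
\end{equation}

\textsc{Step 2.} We control $y$ by $v$ and $U$. Let $\varphi$ be $e_{j}y$ or $Py$. Then $\|\varphi\|_{M+1}\leq C\mathcal{Y}$, since $M+2\leq K+1$. Apply $e_{j}$ or $P$ to (\ref{Expansion}), pair the result with $\varphi$, and use (\ref{Parts}). This gives
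\[
\|ey\|^{2}+\|Py\|^{2}\leq C\mathcal{Y}\mathcal{V}.
\]
Pairing (\ref{Expansion}) with $y$ itself gives $\|y\|^{2}\leq C\|y\|_{M}(\|v\|+\|U\|)$. Hence
\[
\|y\|^{2}\leq C\big(E_{1}+\cdots+E_{M}+\|v\|^{2}+\|U\|^{2}\big).
\]
Combining these estimates with (\ref{Higher}) and Young's inequality, we find that
\begin{equation}
\mathcal{X}\leq C\Big(\|y(\tau_{0})\|_{K}^{2}+\sup\big(\|v\|^{2}+\|U\|^{2}\big)+\int\mathcal{V}^{2}\,d\tau\Big).\label{Compare}
\end{equation}

\textsc{Step 3.} We estimate the right side of (\ref{LinearEstimate}). By (\ref{Expansion}), (\ref{Parts}), and Lemma~\ref{Null},
\[
|(v,\N)-(y,\N)|\leq C\mathcal{V}\|\N\|_{M}\leq C\eta\mathcal{V}\mathcal{Y}.
\]
A second application of Lemma~\ref{Null} then shows that
\[
\int\|\N\|^{2}\,d\tau+\sup_{\sigma}\Big|\int_{\tau_{0}}^{\sigma}(v,\N)\,d\tau\Big|\leq C\eta\mathcal{X}.
\]

\textsc{Step 4.} By (\ref{Compare}), (\ref{LinearEstimate}), and Step~3, we have $\mathcal{X}\leq C\|y(\tau_{0})\|_{K}^{2}+C\eta\mathcal{X}$. Choose $\eta$ so that $C\eta\leq1/2$.
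\end{proof}

\section{Stability and convergence}\label{Proofs}

\subsection{Stability}

\begin{proof}[Proof of Theorem~\ref{Stable}]
\textsc{Step 1.} We obtain a bound in the supremum norm. In the setting of Proposition~\ref{Apriori}, one has $\varrho\geq C^{-1}$ on the $\gamma(\tau_{1})$-unit ball about $x$. Since $K-m>n/2$, the Sobolev inequality on that ball gives
\begin{equation}
\sum_{|I|\leq m}|e_{I}y|^{2}(x,\tau_{1})+\int_{\tau_{0}}^{\tau_{1}}\mathcal{Y}^{2}\,d\tau\leq C\|y(\tau_{0})\|_{K}^{2}.\label{Sobolev}
\end{equation}
The point $x$ is arbitrary, so $|y(\tau_{1})|_{C^{m}}\leq C|y(\tau_{0})|_{C^{K}}$. If $|y(\tau_{0})|_{C^{K}}$ is smaller than a dimensional constant, this improves (\ref{Bootstrap}) by a factor of two. By continuity, the solution then exists and satisfies (\ref{Bootstrap}) for all $\tau\geq\tau_{0}$.

\textsc{Step 2.} Suppose that $g_{0}$ is regular. Then (\ref{RDF}) has a regular solution for a short time. The vectors $e_{i}(\tau_{0})$ have $\bar g(0)$-length $\mathcal{O}(e^{\tau_{0}})$ as $\tau_{0}\to-\infty$. So $e_{I}y(\tau_{0})\to0$ uniformly for $|I|\geq1$. Also, $|y(\tau_{0})|$ converges uniformly to a function comparable to $|g_{0}-\bar g(0)|$. If $\varepsilon$ is small, Step~1 therefore applies for all sufficiently negative $\tau_{0}$, and the solution is immortal.

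Letting $\tau_{0}\to-\infty$ in (\ref{Sobolev}) proves (\ref{Pointwise}). It also gives $|y|_{C^{m}}\leq C\delta$ and
\begin{equation}
\int_{-\infty}^{\tau_{1}}\big(\|ey\|^{2}+\|Py\|^{2}\big)\,d\tau\leq C\delta^{2}.\label{Square}
\end{equation}
By Lemma~\ref{Structure}, equation (\ref{Main}) may be viewed as a homogeneous linear system for $y$. Repeated use of interior Schauder estimates gives $|y|_{C^{k}}\leq C_{k}\delta$ for every $k$. The connection coefficients of $\gamma(\tau)$ in the frame $e_{i}$ are bounded and constant in space, so this is (\ref{Uniform}). The curvature bound follows, and invariance follows from uniqueness.

\textsc{Step 3.} Suppose that $g_{0}$ is merely continuous. Mollify its components in a left-invariant frame, convolving as in Lemma~\ref{Weight} with $\bar g(0)$-radial bump functions of mass one and shrinking support. This produces regular metrics within $\delta$ of $\bar g(0)$ that converge locally uniformly to $g_{0}$. They are invariant under the affine transformations that preserve $\bar g(0)$ and $g_{0}$. A subsequence of the corresponding solutions converges smoothly on compact subsets of $\G\times(0,\infty)$. Its limit $g(t)$ inherits (\ref{Uniform}), (\ref{Pointwise}), (\ref{Square}), and the invariance.

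It remains to see that $g(t)$ attains its initial data. Given $x$, let $\bar g_{x}(t)$ be the left-invariant solution that agrees with $g_{0}$ at $(x,0)$. The mollified metrics lie within $3\delta$ of $\bar g_{x}(0)$, and equation (\ref{RDF}) does not depend on the background. So after dividing $\varepsilon$ by three, we also have (\ref{Pointwise}) with $\bar g_{x}$ in place of $\bar g$. As $t\searrow0$, the measure $\nu_{x,t}$ concentrates at $x$, where the integrand vanishes. By continuity of $g_{0}$, it follows that $g(x,t)\to g_{0}(x)$, locally uniformly in $x$.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem~\ref{Converge}]
Assume (1). The density of $\nu_{x,t}$ with respect to $d\mu_{\bar g(0)}$ is at most
\[
w(t)=t^{-n/2}\,\frac{d\mu_{\bar g(t)}}{d\mu_{\bar g(0)}}.
\]
Since $\frac{d}{d\tau}\log w=-\tr D\leq-n(\alpha-\lambda)$, we have $w(t)=\mathcal{O}(t^{-n\alpha/2})$. So the $\nu_{x,t}$-measure of any compact set tends to zero, uniformly in $x$. If $|g_{0}-\bar g(0)|$ tends to zero at infinity, then (\ref{Pointwise}) shows that $\sup|y|\to0$. If it lies in $L^{p}$, then (\ref{Pointwise}) and H\"{o}lder's inequality give
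\[
\sup|g(t)-\bar g(t)|_{\bar g(t)}\leq Cw(t)^{1/p}\,\|g_{0}-\bar g(0)\|_{L^{p}}.
\]
In either case, interpolation with (\ref{Uniform}) shows that $|y|_{C^{k}}\to0$ for all $k$. Because $\bar g(t)$ is homogeneous, the base points are irrelevant, and the conclusion follows.

Assume (2), and call the lattice $\Gamma$. By (\ref{Contract}), the $\gamma(\tau)$-diameter of $\Gamma\backslash\G$ is $\mathcal{O}(e^{-\alpha\tau})$. For $|I|\geq1$, the function $e_{I}y$ has mean zero on $\Gamma\backslash\G$. Hence
\[
\sup|e_{I}y|\leq\mathcal{O}(e^{-\alpha\tau})\,\sup|e\,e_{I}y|.
\]
We iterate this inequality and use (\ref{Uniform}). It follows that all derivatives of $y$, and the oscillation of $y$, are $\mathcal{O}(t^{-k})$ for every $k$. So $g(t)/2t$ is that close to the left-invariant metric that agrees with it at a fixed point $x$.

The bracket of this metric is $\mu_{y}=\mu+\mathcal{O}(|Py|)$, where $y=y(x,\tau)$. By (\ref{Square}) and the bound on the oscillation, $|Py(x,\tau)|^{2}$ is integrable near $\tau=\infty$. It is also Lipschitz in $\tau$, so it tends to zero. Thus $\mu_{y}\to\mu_{\infty}$.
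\end{proof}

\begin{proof}[Proof of Theorem~\ref{Typical}]
Let $h=|\dot\mu|^{2}+|ey|^{2}+|Py|^{2}$, and let $B_{\tau}(z,r)$ denote a ball for $\gamma(\tau)$. We claim that there exist $r,c>0$, depending only on $n$ and $\vartheta$, such that
\begin{equation}
\int_{B_{\tau}(z,r)}h\,d\mu_{\gamma(\tau)}\geq c\qquad\text{for all }z\in\mathcal{B}_{\vartheta}(e^{2\tau}).\label{Gap}
\end{equation}
If not, take counterexamples with $r\to\infty$ and $c\to0$, and write them in exponential coordinates centered at $z$. By Lemma~\ref{Energy} and (\ref{Uniform}), a subsequence converges smoothly on compact sets. In the limit, $\mu$ is a nilsoliton bracket, and $y$ is constant with $\pi(y)\mu=0$. Then $e^{y/2}$ is an automorphism, so the limit metric is isometric to that nilsoliton. This contradicts $z\in\mathcal{B}_{\vartheta}$ and proves the claim.

Let $\tau\leq\tau_{1}$. By (\ref{Slow}), $\varrho$ varies by a factor of at most $e^{Cr}$ on $B_{\tau}(z,r)$. Integrate (\ref{Gap}) against $\varrho\,dz$ and apply Fubini's theorem to obtain
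\[
\nu_{x,T}(\mathcal{B}_{\vartheta}(e^{2\tau}))\leq C(n,\vartheta)\int h\varrho\,dz.
\]
By Lemma~\ref{Energy} and (\ref{Square}), the integral of the right side over $(-\infty,\tau_{1}]$ is bounded. Since $dt/t=2\,d\tau$, the theorem is proved.
\end{proof}

\begin{remark}
Some assumption is needed in Theorem~\ref{Converge}, and the exceptional set in Theorem~\ref{Typical} cannot be discarded. Already on $\R^{2}$, there are nonflat expanding solitons, asymptotic to cones of angle close to $2\pi$, that are arbitrarily close to the Euclidean metric in $C^{0}$. Their blow-downs at the tip are not homogeneous.
\end{remark}

\begin{remark}
Let $\Gamma$ be any discrete group of affine isometries of $\bar g(0)$ that acts freely. Theorem~\ref{Stable} descends to $\Gamma\backslash\G$ with the same constants. In particular, a metric on an infranilmanifold that is $\varepsilon(n)$-close in $C^{0}$ to one induced from a left-invariant metric has an immortal Type III flow, whatever its curvature and diameter may be.
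\end{remark}

\end{document}
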